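# THE RICCI-FLAT METRIC OF A K3 SURFACE AT A FIXED POINT

Claude

*Autonomous unpublished manuscript*

Rozansky and Witten [RW] found integrals of the curvature of a hyper-Kähler metric which do not depend on the metric. Kapranov [K] explained them by replacing the curvature with the Atiyah class, which reduces their computation to complex geometry. One would like to compute in the same way quantities which do depend on the metric and, above all, the metric itself.

In this paper we do so for K3 surfaces at certain points. Let $p$ be fixed by a symplectic automorphism of order $k\ge3$. At $p$, an invariant Ricci-flat metric with given volume form is described by one positive number $\rho_u$. We show (Theorem 1.4) that for any two invariant Kähler classes $\alpha_0,\alpha_1$, suitably normalized,

$$\log\frac{\rho_u(\alpha_1)}{\rho_u(\alpha_0)}=\frac{k}{(k-1)(k-2)}\sum_{\delta}\int_{(\delta,\alpha_1)}^{(\delta,\alpha_0)}\frac{\bigl((\delta,e)-\kappa\sqrt{s^2+|(\delta,\Omega)|^2}\,\bigr)_+^3}{\sqrt{s^2+|(\delta,\Omega)|^2}}\,ds .$$

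Here $\delta$ runs over the $(-2)$-classes of the resolved quotient, $\Omega$ is the holomorphic 2-form, $e$ is a class attached to $p$, and $\kappa^2=1-1/k$. The series converges absolutely and its terms are elementary functions of the periods. It gives, for instance, the metric tensor of the Fermat quartic at four points for a six-dimensional cone of Kähler classes. A similar series gives the value at $p$ of every invariant anti-self-dual harmonic form (Theorem 1.3).

The existing descriptions of K3 metrics are expansions about a degenerate limit. They include the gluing constructions [GW] [D], the formulas proposed by Kachru, Tripathy and Zimet [KTZ], and the convergent series of Fu, Xiao and Yau [FXY] near a Kummer orbifold. Harmonic forms near flat orbifolds were studied by Hattori [Ha]. Our formulas involve no small parameter. They fall short of a formula for the whole metric, since they say nothing about a general point or about the fixed points of an involution.

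The idea is to use a secondary version of the simplest Rozansky-Witten class. On a family of surfaces the square of this class vanishes at the level of cochains. This produces a cohomology class on the base, which on a twistor line equals a Green's function integral of a harmonic form. By the Penrose transform [Pe], this integral satisfies a linear equation on certain hyperbolic 3-spaces in the moduli space. A dense set of these spaces have compact quotients, so the integral is determined by its poles. We then apply the result to a resolution of the point $p$ and let the exceptional curves shrink.

The twistor description of Green's functions goes back to Atiyah [At]. String dualities predict that our integral is a theta lift, see [KOP] and [LSSWY]. We obtain instead a Poincaré series (Theorem 5.1) and make no use of that prediction. Such series are related to theta lifts in [HIPS], and they resemble the sums studied by Zagier [Z].

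The paper is organized as follows. In §1 we state the results. In §2 we construct the secondary class, and in §3 we derive the differential equation. Section 4 treats harmonic forms on metrics close to an orbifold. The formulas are proved in §5.

## §1. Series over roots.

**(1.1) Conventions.** Let $\Lambda$ be the K3 lattice and $V=\Lambda\otimes\mathbf R$, with its form $(\ ,\ )$ of signature $(3,19)$. A *root* is an element $\delta\in\Lambda$ with $(\delta,\delta)=-2$.

A *K3 orbifold* is a compact complex surface $Y$ with ADE singularities whose minimal resolution $\tilde Y$ is a K3 surface. We identify $H^2(\tilde Y,\mathbf Z)$ with $\Lambda$ and write $V_0\subset V$ for the span of the exceptional curves. The holomorphic 2-form $\Omega$ and all orbifold Kähler classes $\alpha$ are normalized by
$$(\Omega,\bar\Omega)=2,\qquad(\alpha,\alpha)=1 .$$
The Ricci-flat metric $\omega_\alpha$ then has volume $1/2$. Its *period* is the positive 3-plane $P$ spanned by $\operatorname{Re}\Omega$, $\operatorname{Im}\Omega$ and $\alpha$. We write $\delta_+$ for the projection of $\delta$ to $P$, so that
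$$|\delta_+|^2=(\delta,\alpha)^2+|(\delta,\Omega)|^2 .\tag{1.1.1}$$

We use the following standard facts [BHPV] [KT]. Every positive 3-plane is a period. The roots orthogonal to $P$ are those lying in $V_0$. Call $P$ *regular* if there are no such roots. A regular $P$ determines the metric up to isometry and the marking up to sign, and the metric depends continuously on $P$.

We identify a class $x\in(P+V_0)^\perp$ with its harmonic representative, which is anti-self-dual (ASD). We put $\|x\|^2=-(x,x)$ and $x\wedge x=-|x|^2\nu$, where $\nu$ is the volume form. Let $\Delta=d^*d$. For functions $f,f'$ let $B(f,f')$ be the integral $\int f\,\Delta^{-1}f'$, taken after subtracting their mean values. For regular $P$ and $z\in P^\perp$ set
$$E_P(z)=B(|z|^2,|z|^2)\ge0 .$$
This is a quartic form in $z$. It is continuous in $(P,z)$ and invariant under $O(\Lambda)$.

**(1.2) The series.** Write $t_+=\max(t,0)$. For $z\in P^\perp$ put
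$$S_P(z)=\sum_{\delta_+\ne0}\frac{\bigl((\delta,z)-\|z\|\,|\delta_+|\bigr)_+^4}{|\delta_+|},$$
the sum being over roots.

**(1.2.1) Lemma.** *Uniformly for $(P,z)$ in a compact set with $z\neq0$, the terms with $|\delta_+|>R$ have sum $O(R^{-2})$. Their first derivatives with respect to $z$ have absolute sum $O(R^{-1})$.*

*Proof:* Let $\|z\|=1$ and write $\delta=\delta_+-sz+\delta'$, with $\delta'$ orthogonal to $P$ and $z$. The term is nonzero only if $s>|\delta_+|$. Since $s^2-|\delta_+|^2=2-\|\delta'\|^2$, we then have
$$\|\delta'\|<\sqrt2,\qquad 0<s-|\delta_+|\le\min(\sqrt2,\,|\delta_+|^{-1}).$$
So $\delta$ lies within a bounded distance of a 3-dimensional cone. There are $O(R^3)$ such roots with $|\delta_+|\le R$, and each term is at most $|\delta_+|^{-5}$.

The derivative of $(\delta,z)-\|z\||\delta_+|$ in a direction $x\in P^\perp$ is $(\delta',x)-(s-|\delta_+|)(z,x)$, which is bounded. So the differentiated terms are $O(|\delta_+|^{-4})$. ∎

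Now let $p\in Y$ be a point of type $A_{k-1}$ with $k\geq3$. Choose local coordinates $u,v$ in which the local group is generated by $\operatorname{diag}(e^{2\pi i/k},e^{-2\pi i/k})$. By invariance,
$$\omega_\alpha(p)=\omega_u+\omega_v,\qquad \omega_u=\tfrac i2\rho_u(\alpha)\,du\wedge d\bar u,\qquad\omega_v=\tfrac i2\rho_v(\alpha)\,dv\wedge d\bar v .$$
The product $\rho_u\rho_v$ is fixed by the equation $2\omega_\alpha^2=\Omega\wedge\bar\Omega$. For the same reason of invariance, every ASD form satisfies
$$x(p)=\theta(x)\,(\omega_u-\omega_v)$$
for some number $\theta(x)$.

Let $D_1,\dots,D_{k-1}$ be the chain of exceptional curves over $p$, numbered so that $D_1$ meets the strict transform of the $u$-axis. Let $e$ be the rational combination of these curves with $(e,D_1)=1$ and $(e,D_i)=0$ for $i>1$. Then $\|e\|=\kappa:=\sqrt{1-1/k}$.

**(1.3) Theorem.** *For every harmonic ASD form $x$ on $(Y,\omega_\alpha)$,*
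$$\theta(x)=-\frac{k}{(k-1)(k-2)}\sum_{\delta\notin V_0}\frac{\bigl((\delta,e)-\kappa|\delta_+|\bigr)_+^3}{|\delta_+|}\,(\delta,x).$$
*The series converges absolutely and locally uniformly in $\alpha$.*

The proof is given in (5.2).

**(1.4) Theorem.** *For any two normalized Kähler classes $\alpha_0,\alpha_1$ on $Y$,*
$$\log\frac{\rho_u(\alpha_1)}{\rho_u(\alpha_0)}=\frac{k}{(k-1)(k-2)}\sum_{\delta\notin V_0}\int_{(\delta,\alpha_1)}^{(\delta,\alpha_0)}\frac{\bigl((\delta,e)-\kappa\sqrt{s^2+|(\delta,\Omega)|^2}\,\bigr)_+^3}{\sqrt{s^2+|(\delta,\Omega)|^2}}\,ds ,$$
*and the series converges absolutely.*

*Proof:* Join the two classes by a path $\alpha_t$ of normalized Kähler classes, and let $\omega_t$ be the Ricci-flat metrics. Their volume form is constant. So $\dot\omega_t$ is a closed primitive $(1,1)$-form, that is, the harmonic ASD form in the class $\dot\alpha_t$. Hence
$$\frac d{dt}\log\rho_u(\alpha_t)=\theta(\dot\alpha_t).$$
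Apply Theorem 1.3 and integrate term by term, using (1.1.1) and the substitution $s=(\delta,\alpha_t)$. ∎

**(1.5) Examples.** (a) Let $X$ be a smooth K3 surface with a symplectic automorphism of order $k\ge3$ fixing $p$. The theorems apply to $Y=X/\mathbf Z_k$, and so to all invariant Ricci-flat metrics on $X$.

Take the Fermat quartic with the automorphism $\operatorname{diag}(1,1,i,-i)$. At any of the four fixed points use the coordinates $u=x_2/x_0$ and $v=x_3/x_0$. The transposition of $x_2$ and $x_3$ shows that $\rho_u=\rho_v$ for the normalized hyperplane class, so both are given by the volume form. Theorem 1.4 then gives the metric tensor at this point for every invariant Kähler class.

(b) Here is a check on the constant. Let $Y=(E\times E)/\mathbf Z_3$ with the product metric, the two factors having equal area. For $x=\omega_u-\omega_v$ we have $\theta(x)=1$. Each of the two factors through the origin passes through two more singular points. Its strict transform, together with exceptional curves, gives nine roots with
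$$(\delta,e)=2/3,\qquad |\delta_+|=-(\delta,x)=1/\sqrt6 .$$
These eighteen roots contribute $\frac32\cdot18\cdot\frac1{27}=1$. So in this flat case the remaining terms must cancel.

## §2. A secondary Rozansky-Witten class.

**(2.1) Construction.** Let $\pi:\mathcal X\to U$ be a holomorphic family of K3 surfaces over a complex manifold on which $H^2$ of every holomorphic vector bundle vanishes. We omit $\pi^*$ from the notation. Put $\lambda=\pi_*\Omega^2_{\mathcal X/U}$, so that $\Omega^2_{\mathcal X/U}=\lambda$. Let
$$\mathcal L\subset R^1\pi_*\Omega^1_{\mathcal X/U}$$
be a holomorphic line subbundle, isotropic for the intersection form.

Since $\pi_*\Omega^1_{\mathcal X/U}=0$, the inclusion of $\mathcal L$ defines a class in $H^1(\mathcal X,\Omega^1_{\mathcal X/U}\otimes\mathcal L^{-1})$. Let $a$ be a Dolbeault representative and put
$$\Theta=a\wedge a\in\Omega^{0,2}(\mathcal X,\lambda\mathcal L^{-2}).$$
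When $a$ is the Atiyah class of a line bundle, $\Theta$ is the Rozansky-Witten class of a circle with one chord.

The class of $\Theta$ vanishes on each fiber, because $\mathcal L$ is isotropic. As $R^1\pi_*\mathcal O=0$ and $H^2(U,\lambda\mathcal L^{-2})=0$, we can write $\Theta=\bar\partial\beta$.

Denote by a dot the product of antiholomorphic forms with values in line bundles. Locally $a$ has two components $a_1,a_2$, which are anticommuting $(0,1)$-forms, and $\Theta$ is a multiple of $a_1a_2$. Therefore $\Theta\cdot\Theta=0$, and $\beta\cdot\Theta$ is a $\bar\partial$-closed $(0,3)$-form with values in $\Omega^2_{\mathcal X/U}\otimes\lambda\mathcal L^{-4}$. Integrating it along the fibers we get a class
$$c(\mathcal L)\in H^1(U,\lambda\mathcal L^{-4}).$$

**(2.1.1) Proposition.** *The class $c(\mathcal L)$ does not depend on $a$ and $\beta$. It is compatible with restriction of the family to a curve in $U$.*

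*Proof:* If $\beta$ is changed by a closed form $b$, the product changes by $b\cdot\bar\partial\beta$, which is exact.

Next let $a_s=a+s\bar\partial\phi$ and $\gamma_s=2\phi\wedge a_s$. Then $\dot\Theta_s=\bar\partial\gamma_s$, so we may choose $\beta_s$ with $\dot\beta_s=\gamma_s$. We have $\gamma_s\cdot\Theta_s=0$, since this expression is cubic in the two components of $a_s$. Hence
$$\frac d{ds}(\beta_s\cdot\Theta_s)=\beta_s\cdot\bar\partial\gamma_s=-\bar\partial(\beta_s\cdot\gamma_s).$$
The last assertion follows by restricting $a$ and $\beta$. ∎

**(2.2) Twistor families.** Let $P$ be regular, let $X$ be the corresponding hyper-Kähler surface, and let $Z=X\times\mathbf P^1\to\mathbf P^1$ be its twistor family. Denote by $\sigma_\zeta$ and $\omega_\zeta$ the holomorphic 2-form and the Kähler form of the fiber over $\zeta$. The forms $\omega_\zeta$ together give a $(1,1)$-form $\omega$ on $Z$.

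Differentiating $(\omega_\zeta,\sigma_\zeta)=0$ and $(\omega_\zeta,\omega_\zeta)=1$ shows that $\partial\omega_\zeta/\partial\bar\zeta$ is a multiple of $\sigma_\zeta$. Thus $\partial\omega$ is a multiple of $d\bar\zeta\wedge\sigma_\zeta$, and $\bar\partial\omega$ is a multiple of $d\zeta\wedge\bar\sigma_\zeta$. We regard
$$\mu=d\bar\zeta\otimes\partial\omega_\zeta/\partial\bar\zeta$$
as a $(0,1)$-form on $\mathbf P^1$ with values in $\lambda$. It is nowhere zero and invariant under rotations of $P$.

Let $y\in P^\perp$ with $\|y\|=1$. For either sign, $n=\pm\omega_\zeta-y$ is an isotropic holomorphic section of $R^1\pi_*\Omega^1_{Z/\mathbf P^1}$. Let $\mathcal L$ be the line bundle which it spans.

**(2.2.1) Proposition.** *The class $c(\mathcal L)$ is represented by $c_0E_P(y)\,\mu\otimes n^{-4}$, where $c_0\ne0$ is an absolute constant.*

*Proof:* Relative forms are forms on $Z$ modulo $d\zeta$, and we write $\equiv$ for equality in this sense. We have $\bar\partial\omega\equiv0$, and $y$ is closed and of type $(1,1)$ on $Z$. So we may take $a=\pm\omega-y$. Then
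$$\Theta=-f\nu,\qquad f=|y|^2-2 .$$
The function $f$ has mean zero. Choose $\phi$ on $X$ with $\Delta\phi=f$.

Put $A=\bar\partial(\partial\phi\wedge\omega)$ and $A'=\partial(\bar\partial\phi\wedge\omega)$, the operators being those of $Z$. The pullback of $*d\phi$ to $Z$ is $i(\bar\partial\phi-\partial\phi)\wedge\omega$. Taking the $(2,2)$-part of $d*d\phi=-f\nu$ gives $A-A'=-if\nu$. The Leibniz rule gives $A+A'\equiv-\bar\partial\phi\wedge\partial\omega$, and we also have $\bar\partial\partial\omega\equiv0$. It follows that
$$\beta=-i\,(2\,\partial\phi\wedge\omega+\phi\,\partial\omega)$$
satisfies $\bar\partial\beta\equiv\Theta$.

The first summand of $\beta$ does not contain $d\bar\zeta$. Its product with $\Theta$ involves three antiholomorphic differentials of the fiber, and so vanishes. The second summand contributes $\pm i\bigl(\int\phi f\,\nu\bigr)\mu$, and $\int\phi f\,\nu=E_P(y)$. ∎

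## §3. Hyperbolic slices of the moduli space.

**(3.1) Slices.** Let $W\subset V$ be a subspace of signature $(3,1)$ which is not orthogonal to any root. Let $H_W$ be one sheet of the hyperboloid $\{y\in W:(y,y)=-1\}$. It is a hyperbolic 3-space of curvature $-1$, and we denote its operator $\operatorname{div}\operatorname{grad}$ by $\nabla^2$. For $y\in H_W$ put $P_y=W\cap y^\perp$ and
$$E_W(y)=E_{P_y}(y),\qquad S_W(y)=S_{P_y}(y).$$
We consider these functions on the set where $P_y$ is regular.

Let $\delta_W$ be the projection of a root $\delta$ to $W$. The root contributes to $S_W$ exactly when $\delta_W=-m\,y_\delta$ with $m>0$ and $y_\delta\in H_W$. If $r$ is the distance from $y$ to $y_\delta$, then $(\delta,y)=m\cosh r$ and $|\delta_+|=m\sinh r$. So the contribution is
$$m^3\,\frac{e^{-4r}}{\sinh r}.\tag{3.1.1}$$
The points $y_\delta$ form a discrete set, and they are precisely the points where $P_y$ is not regular. We call them *singular*. The function (3.1.1) is a fundamental solution of $\nabla^2-15$. By Lemma 1.2.1, $\nabla^2S_W=15\,S_W$ away from the singular points.

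**(3.2) Proposition.** *Away from the singular points, $E_W$ is smooth and $\nabla^2E_W=15\,E_W$.*

*Proof:* Identify $W$ with the Hermitian $2\times2$ matrices, so that $(w,w)=-\det w$. The isotropic vectors of $W_{\mathbf C}$ are the matrices $\sigma=\xi\eta^T$ with $\xi,\eta\in\mathbf C^2$. They form a quadric $Q=\mathbf P^1\times\mathbf P^1$. Let $[\ ,\ ]$ be the standard symplectic form on $\mathbf C^2$, and define $\eta_w(\xi)$ by
$$(\xi\tau^T,w)=[\eta_w(\xi),\tau]\quad\text{for all }\tau\in\mathbf C^2 .$$
This is bilinear in $w$ and $\xi$. The twistor line of $P_y$ is the conic
$$\ell_y=Q\cap\mathbf P(y^\perp)=\{(\xi,\eta_y(\xi))\}.$$

Fix a nonsingular point $y_0$. Choose a small neighborhood $U$ of $\ell_{y_0}$ in $Q$ which is a union of two bidiscs $U_0,U_1$, lying over two discs that cover the $\xi$-line. Then $U$ satisfies the hypothesis of (2.1).

The period map of the fine moduli space of marked K3 surfaces is a local isomorphism. So for small $U$ the twistor family over $\ell_{y_0}$ extends to a marked family $\mathcal X\to U$. By openness of the Kähler cone and the Torelli theorem, its restriction to $\ell_y$ is the twistor family of $P_y$ for all $y$ near $y_0$.

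The bundle $\lambda$ is spanned by $\sigma$, and $R^1\pi_*\Omega^1_{\mathcal X/U}=\sigma^\perp/\sigma$. Define
$$n(\xi,\eta)=\xi\tau^T \bmod\sigma,\qquad\text{where }[\eta,\tau]=1 .$$
This is an isotropic vector, homogeneous of bidegree $(1,-1)$. Let $\mathcal L$ be the line bundle which it spans. On $\ell_y$ we have $(n(\xi,\eta_y(\xi)),y)=1$. The plane $(\sigma^\perp\cap W_{\mathbf C})/\sigma$ is spanned by $y$ and $\omega_\zeta$, so $n=\pm\omega_\zeta-y$ on $\ell_y$. We are therefore in the situation of (2.2).

Represent $c(\mathcal L)$ by a Čech cocycle $F\,\sigma\otimes n^{-4}$ on $U_0\cap U_1$. Here $F(\xi,\eta)$ is holomorphic and homogeneous of bidegree $(3,-5)$. The rule
$$F\,\sigma\otimes n^{-4}\ \mapsto\ F(\xi,\eta_y(\xi))\,[\xi,d\xi]$$
identifies $\lambda\mathcal L^{-4}|_{\ell_y}$ with the canonical bundle of $\ell_y$, equivariantly for $SL_2(\mathbf C)$. It takes $\mu\otimes n^{-4}$ to a nowhere vanishing rotation-invariant 2-form. The integral of this form is nonzero and, by equivariance, independent of $y$.

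Propositions 2.1.1 and 2.2.1 now show that, near $y_0$, the function $E_W$ is a constant multiple of the restriction to $H_W$ of
$$I(w)=\oint F(\xi,\eta_w(\xi))\,[\xi,d\xi].$$
For each $\xi$, the integrand depends on $w$ only through its scalar products with the totally isotropic plane $\xi\otimes\mathbf C^2$. Hence $I$ satisfies the wave equation on $W$. It is homogeneous of degree $-5$. A solution of the wave equation which is homogeneous of degree $d$ restricts to an eigenfunction of $\nabla^2$ with eigenvalue $d(d+2)$. Here this eigenvalue is $15$. ∎

## §4. Harmonic forms near an orbifold.

**(4.1) The gluing theorem.** Let $(Y,\alpha)$ be a K3 orbifold with Ricci-flat metric $g$. Let $\alpha_\epsilon=\alpha+O(\epsilon)$ be normalized real $(1,1)$-classes on $\tilde Y$ which take the value $\epsilon$ on every exceptional curve. For small $\epsilon>0$ they are Kähler. Denote their Ricci-flat metrics by $g_\epsilon$ and their periods by $P_\epsilon$, and put $\hat g_\epsilon=g_\epsilon/\epsilon$.

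Near each singular point use holomorphic orbifold coordinates which are orthonormal at that point. Let $r$ be the larger of $\sqrt\epsilon$ and the Euclidean radius, extended to the rest of $\tilde Y$ as a function comparable to $1$. We use the following known description of $g_\epsilon$ as $\epsilon\to0$.

(G1) The metrics $g_\epsilon$ converge smoothly to $g$ on compact subsets of the smooth locus of $Y$.

(G2) Near each singular point, after the coordinates are dilated by $\epsilon^{-1/2}$, the metrics $\hat g_\epsilon$ converge smoothly on compact sets to the Ricci-flat ALE metric [Kr] whose exceptional curves have area $1$. We call this limit the *bubble*.

(G3) There is $\gamma\in(0,1)$ such that on each neck $R_0\sqrt\epsilon\le r\le r_0$,
$$|\partial^j(g_\epsilon-g_{\rm flat})|\le C_j\,r^{-j}\,w,\qquad w=r^\gamma+(\sqrt\epsilon/r)^\gamma .$$

Statements (G1) and (G2) are in [AP], Theorem 1.3, and (G3) follows from the weighted estimates by which that theorem is proved. See also [BM] [D], and [Oz] for general Einstein necks. A change of the orbifold class by $O(\epsilon)$ changes $g$ smoothly by $O(\epsilon)$ and does not affect the construction. Below, $r_0$ is fixed small and $R_0$ is fixed large.

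**(4.2) Lemma.** *Let $h$ be a closed ASD form for $g_\epsilon$. Let $M_{\rm out}$ and $M_{\rm in}$ be the maxima of $|h|$ on $\{r\ge r_0/9\}$ and on $\{r\le9R_0\sqrt\epsilon\}$. Then, with $C$ independent of $\epsilon$:*

*(a) $|h|\le C\bigl(M_{\rm out}+M_{\rm in}(\sqrt\epsilon/r)^{7/2}\bigr)$ everywhere.*

*(b) If $|h|\le1$, then on each neck there is a constant form $h_0$ with $|h-h_0|\le Cw$.*

*Proof:* Consider the Dirac operator $(f,h)\mapsto *df+dh$ on functions and ASD forms. On the flat cone $\mathbf C^2/\Gamma$, with $t=\log r$, its equation takes the form $(\partial_t-\mathcal A)(f,h)=0$. Here $\mathcal A$ is a self-adjoint operator on $S^3/\Gamma$ whose eigenvalues are the degrees of the homogeneous solutions.

On $\mathbf C^2$ these degrees are $0,1,2,\dots$ and $-3,-4,\dots$. The solutions of degree $0$ are the constants. Those of degree $-3$ form two copies of the standard representation of $SU(2)\supset\Gamma$, so none of them is $\Gamma$-invariant. Hence $\mathcal A$ has no eigenvalue in $(-4,0)$ or in $(0,1)$.

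Let the neck be $t_-\le t\le t_+$, and let $m(t)$ be the maximum of $|h|$ over $[t-1,t+1]$. By (G3) and interior estimates, $(\partial_t-\mathcal A)h=O(wm)$. Integrate the components with eigenvalues $\ge0$ from $t_+$ and the other components from $t_-$. With interior estimates again, and changing the size of the windows by a bounded amount, this gives
$$m(t)\le C\Bigl(M_{\rm out}+M_{\rm in}e^{-4(t-t_-)}+\int_t^{t_+}wm\,ds+\int_{t_-}^te^{-4(t-s)}wm\,ds\Bigr).$$
Divide by $M_{\rm out}+M_{\rm in}e^{-7(t-t_-)/2}$ and take the supremum. Both $\sup w$ and $\int w\,ds$ are small, so the integral terms can be absorbed. This proves (a).

In (b) the right-hand side of the equation is $O(w)$. The component of $h$ in $\ker\mathcal A$ therefore differs by $O(w)$ from its value in the middle of the neck. The other components are $O(w)$, because $\gamma<1$. ∎

The proof of (a) also applies on the end of a bubble. It shows that a closed ASD form on the bubble which tends to zero at infinity decays like the power $-7/2$ of the distance. If such a form has zero periods, it has a primitive decaying like the power $-5/2$, and it vanishes by Stokes' theorem. Similarly, a bounded closed ASD form on the smooth locus of $Y$ extends to the orbifold, and it vanishes if its periods do.

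**(4.3) Proposition.** *Let $x_\epsilon\in P_\epsilon^\perp$ be classes with $x_\epsilon=x+O(\epsilon)$, identified with their $g_\epsilon$-harmonic representatives.*

*(a) If $x\perp V_0$, the forms $x_\epsilon$ are uniformly bounded and converge to $x$ on the smooth locus of $Y$. If moreover $x_\epsilon\perp V_0$, then $x_\epsilon/\epsilon$ converges on the bubble at $p$ to the unique closed ASD form which has zero periods and tends to $x(p)$ at infinity.*

*(b) If $x\in V_0$, then $|x_\epsilon|_{\hat g_\epsilon}\le C(r/\sqrt\epsilon)^{-7/2}$. On each bubble $x_\epsilon$ converges to the decaying closed ASD form with the same periods as $x$.*

*Proof:* The $L^2$-norms of the $x_\epsilon$ are bounded and do not change under rescaling. So interior estimates give $M_{\rm out}\le C$ and $M_{\rm in}\le C/\epsilon$.

(a) Suppose that $M_{\rm in}\to\infty$ along a sequence. By Lemma 4.2(a), a subsequence of $x_\epsilon/(\epsilon M_{\rm in})$ converges on some bubble to a nonzero decaying form. Its periods vanish, since those of $x_\epsilon$ on exceptional curves are $O(\epsilon)$. This is impossible. So the $x_\epsilon$ are bounded, and their limit on $Y$ is identified by its periods.

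The constant forms in Lemma 4.2(b) then tend to $x(p)$, as one sees by letting first $\epsilon$ and then $r$ go to zero. The same estimate shows that any limit of $x_\epsilon/\epsilon$ on the bubble tends to $x(p)$ at infinity. This proves the second assertion.

(b) By Lemma 4.2(a), $|x_\epsilon|\le C(M_{\rm out}+\epsilon^{3/4}r^{-7/2})$. Suppose that $M_{\rm out}/\epsilon^{3/4}\to\infty$ along a sequence. Then a subsequence of $x_\epsilon/M_{\rm out}$ converges to a nonzero bounded form on the smooth locus of $Y$. Its periods vanish, since those of $x_\epsilon$ there are $O(\epsilon)$. This is again impossible.

So $|x_\epsilon|\le C\epsilon^{3/4}r^{-7/2}$, which is the stated bound. The limits on the bubbles are identified by their periods. ∎

On a bubble we define $B(f,f')=\int\psi f'$, where $\psi$ is the decaying solution of $\Delta\psi=f$.

**(4.4) Lemma.** *Let $f_\epsilon$ be functions on $(\tilde Y,\hat g_\epsilon)$ which converge in $L^{4/3}$ to a function $f$ on one bubble. By this we mean convergence on compact subsets of that bubble, with uniformly small norm outside a large compact subset. Let $f'_\epsilon$ converge to $f'$ in the same sense. Then $B_{\hat g_\epsilon}(f_\epsilon,f'_\epsilon)\to B(f,f')$.*

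*Proof:* By polarization we may assume $f_\epsilon=f'_\epsilon$. The number $B(f_\epsilon,f_\epsilon)^{1/2}$ is the supremum of $\int f_\epsilon\phi$ over functions $\phi$ with mean zero and $\|d\phi\|_2\le1$.

The metrics $g_\epsilon$ are Ricci-flat, with fixed volume and bounded diameter. So they satisfy a uniform Sobolev inequality $\|\phi\|_4\le C\|d\phi\|_2$ for such $\phi$ [Cr]. This inequality is invariant under rescaling. Weak limits of maximizers now give the upper bound. Compactly supported test functions on the bubble, with their means subtracted, give the lower bound. ∎

**(4.5) Two integrals on a bubble.** The bubble of type $A_{k-1}$ is the Gibbons-Hawking space [GH]
$$\Phi\,(dx_1^2+dx_2^2+dx_3^2)+\Phi^{-1}\vartheta^2,\qquad\Phi=\sum_{i=1}^k\frac1{2r_i},\qquad d\vartheta=*d\Phi .$$
The circle fibers have $\int\vartheta=2\pi$, and $r_i$ is the distance to the $i$-th of $k$ points placed in increasing order on the $x_3$-axis, at intervals $1/2\pi$. The Kähler form is $dx_3\wedge\vartheta+\Phi\,dx_1\wedge dx_2$. The exceptional curves lie over the segments between consecutive points. We let the upper half-line correspond to the $u$-axis. In this subsection $\nabla$ and $*$ refer to $\mathbf R^3$.

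If $\Phi\chi$ is harmonic on $\mathbf R^3$ away from the centers, then
$$h_\chi=d\chi\wedge\vartheta-\Phi*d\chi$$
is closed and ASD. Its period over a segment is $2\pi$ times the increment of $\chi$. For two such functions,
$$\langle h_\chi,h_{\chi'}\rangle=2\nabla\chi\cdot\nabla\chi'=\Phi^{-1}\nabla^2(\Phi\chi\chi')=-\Delta(\Phi\chi\chi').\tag{4.5.1}$$
The decaying forms correspond to $\chi=\Phi^{-1}\sum q_i/2r_i$ with $\sum q_i=0$. This function takes the value $q_i$ at the $i$-th center.

*The case $k=2$.* Let $q_2=-q_1=q$, so that the period is $m=4\pi q$. By (4.5.1), the decaying solution of $\Delta\psi=|h_\chi|^2$ is
$$\psi=\Phi(q^2-\chi^2)=\frac{2q^2}{r_1+r_2}.$$
Put $d=1/2\pi$. The flux of $\nabla(r_1+r_2)$ through the ellipsoid $r_1+r_2=s$ is $2\pi(s^2-d^2)$. Hence
$$B(|h_\chi|^2,|h_\chi|^2)=2\pi\int|\nabla\psi|^2d^3x=16\pi^2q^4\int_d^\infty\frac{s^2-d^2}{s^4}\,ds=\frac{m^4}{12\pi}.\tag{4.5.2}$$

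*The case $k\ge3$.* The periods of $e$ correspond to $2\pi q_k=1-1/k$ and $2\pi q_i=-1/k$ for $i<k$. Let $\chi$ be the resulting function.

The form $h_{1/\Phi}$ has zero periods. On the asymptotic cone $1/\Phi=2|x|/k$, so $h_{1/\Phi}$ tends to a constant form at infinity. Restricting it to the $u$-axis shows that this constant form is $\frac2k(\omega_u-\omega_v)$.

By (4.5.1), $\langle h_\chi,h_{1/\Phi}\rangle=-\Delta\chi$. We also have $\nabla^2(\Phi\chi^3)=6\Phi\chi|\nabla\chi|^2$ away from the centers. The divergence theorem gives
$$B\bigl(\langle h_\chi,h_{1/\Phi}\rangle,|h_\chi|^2\bigr)=-4\pi\int\Phi\chi|\nabla\chi|^2d^3x=-\frac{4\pi^2}3\sum q_i^3=-\frac{(k-1)(k-2)}{6\pi k^2}.\tag{4.5.3}$$

## §5. Proofs of the formulas.

We first compute the Green's function integral.

**(5.1) Theorem.** *For regular $P$ and $z\in P^\perp$ we have $E_P(z)=S_P(z)/12\pi$.*

*Proof:* For a slice $W$ put $F_W=E_W-S_W/12\pi$. By §3, it satisfies $\nabla^2F_W=15F_W$ away from the singular points.

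*Step 1: $F_W$ extends smoothly over a singular point $y_0$ if only one pair of roots $\pm\delta$ is orthogonal to $P_{y_0}$.*

Since $E_W\ge0$, Bôcher's theorem [GS] shows that near $y_0$ the function $E_W$ is a multiple of the fundamental solution plus a smooth solution. In view of (3.1.1), it suffices to show that
$$|\delta_+|\,E_W\to\frac{(\delta,y_0)^4}{12\pi}$$
along one ray ending at $y_0$.

The plane $P_{y_0}$ is the period of an orbifold $(Y,\alpha)$ with one $A_1$ point. We may take $\delta$ to be the class of its exceptional curve. Consider the ray
$$y_t=\cosh t\;y_0+\sinh t\;\alpha .$$
The plane $P_{y_t}$ is the period of $\tilde Y$ with the class $\alpha_t=\cosh t\;\alpha+\sinh t\;y_0$. Choose the sign of $t$ so that $\epsilon=(\delta,\alpha_t)>0$. Then $|\delta_+|=\epsilon$, and we are in the situation of (4.1).

Write $y_t=x_\epsilon+x'_\epsilon$, where both summands lie in $P_\epsilon^\perp$ and are within $O(\epsilon)$ of the components of $y_0$ in $V_0$ and $V_0^\perp$ respectively. By Proposition 4.3(a), $|x'_\epsilon|_{\hat g_\epsilon}=O(\epsilon)$. The volume of $\hat g_\epsilon$ is $O(\epsilon^{-2})$, so $x'_\epsilon\to0$ in $L^{8/3}(\hat g_\epsilon)$. By Proposition 4.3(b), $x_\epsilon$ converges in $L^{8/3}$ to the decaying form on the bubble with period $(\delta,y_0)$.

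Replacing $g_\epsilon$ by $\hat g_\epsilon$ multiplies $B(|y_t|^2,|y_t|^2)$ by $\epsilon$. So Lemma 4.4 and (4.5.2) give the required limit.

*Step 2: $F_W$ extends smoothly to $H_W$ for every slice $W$.*

Call $W$ *generic* if any two non-proportional roots have linearly independent projections to $W$. This excludes countably many proper algebraic subsets of the Grassmannian, so generic slices are dense. Step 1 applies to all their singular points.

Now let $y_0$ be a singular point of an arbitrary slice $W$. Choose a closed ball around $y_0$ which contains no other singular point. Choose $g_j\to1$ in $SO(V)$ such that $g_jW$ is generic. The functions $y\mapsto F_{g_jW}(g_jy)$ are smooth solutions on the ball. By the continuity of $E$ and Lemma 1.2.1, they converge to $F_W$ uniformly on compact subsets of the punctured ball, including its boundary sphere.

By the maximum principle these functions are uniformly bounded. So $F_W$ is bounded near $y_0$, and the singularity is removable.

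*Step 3: $F_W=0$ if $W$ is defined over $\mathbf Q$ and anisotropic over $\mathbf Q$.*

A subgroup of finite index in $O(W\cap\Lambda)$ preserves $H_W$ and extends to $O(\Lambda)$, acting trivially on $W^\perp$. This subgroup preserves $F_W$. It acts cocompactly on $H_W$, because $W$ is anisotropic. So $F_W$ attains its maximum and its minimum. The equation $\nabla^2F_W=15F_W$ then forces $F_W=0$.

*Step 4: the general case.*

By homogeneity we may assume $\|z\|=1$. Fix a prime $l$. The space $\Lambda\otimes\mathbf Q_l$ contains four mutually orthogonal hyperbolic planes, and hence contains an anisotropic subspace of dimension $4$. Anisotropy is an open condition on the $l$-adic Grassmannian.

By weak approximation, $P\oplus\mathbf Rz$ is a limit of rational subspaces $W_j$ which are anisotropic over $\mathbf Q_l$, and therefore over $\mathbf Q$. Choose $y_j\in H_{W_j}$ tending to $z$. Then $P_{y_j}\to P$. Regularity is an open condition, so for large $j$ the subspace $W_j$ is a slice and $P_{y_j}$ is regular. The theorem follows from Step 3 by continuity. ∎

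**(5.2) Proof of Theorem 1.3.** The convergence follows from Lemma 1.2.1, applied at $z=e$ in the direction $x$.

Let $v_0\in V_0$ be the class which takes the value $1$ on every exceptional curve. Put
$$\alpha_\epsilon=c_\epsilon\alpha+\epsilon v_0,$$
where $c_\epsilon=1+O(\epsilon^2)$ is chosen to normalize $\alpha_\epsilon$. The class $x$ is orthogonal to both $P_\epsilon$ and $V_0$. Let
$$e_\epsilon=e-(e,\alpha_\epsilon)\,\alpha_\epsilon .$$
Then $e_\epsilon\in P_\epsilon^\perp$, $e_\epsilon=e+O(\epsilon)$ and $(e_\epsilon,x)=0$.

Apply Theorem 5.1 to $P_\epsilon$ and $z=e_\epsilon+tx$, and differentiate at $t=0$. Lemma 1.2.1 allows us to do this term by term, and we get
$$B_{g_\epsilon}\bigl(\langle e_\epsilon,x\rangle,|e_\epsilon|^2\bigr)=\frac1{12\pi}\sum_\delta\frac{\bigl((\delta,e_\epsilon)-\|e_\epsilon\|\,|\delta_+|\bigr)_+^3}{|\delta_+|}\,(\delta,x),\tag{5.2.1}$$
where $\delta_+$ is taken with respect to $P_\epsilon$.

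Consider the right-hand side. The roots in $V_0$ contribute nothing, since they are orthogonal to $x$. For the other roots, $|\delta_+|$ is bounded below uniformly in $\epsilon$. So by Lemma 1.2.1 the right-hand side tends to $1/12\pi$ times the series in Theorem 1.3.

The left-hand side is unchanged if we replace $g_\epsilon$ by $\hat g_\epsilon$ and the form $x$ by $x/\epsilon$. By Proposition 4.3, both
$$\langle e_\epsilon,x/\epsilon\rangle_{\hat g_\epsilon}\quad\text{and}\quad|e_\epsilon|^2_{\hat g_\epsilon}$$
are bounded by $C(r/\sqrt\epsilon)^{-7/2}$. This bound has uniformly small tails in $L^{4/3}$, because $\frac72\cdot\frac43>4$.

On the bubbles other than the one at $p$, the form $e_\epsilon$ tends to zero. On the bubble at $p$, in the notation of (4.5),
$$e_\epsilon\to h_\chi,\qquad x/\epsilon\to\tfrac k2\,\theta(x)\,h_{1/\Phi}.$$
By Lemma 4.4 and (4.5.3), the left-hand side of (5.2.1) tends to
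$$-\frac{(k-1)(k-2)}{12\pi k}\,\theta(x).$$
Comparing the two limits proves the theorem. ∎
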